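# The sharp entropy threshold for blenders of every central dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moreira and Silva proved that a horseshoe with upper stable dimension larger than 1 can be smoothly perturbed into a blender that gains one dimension. We prove that it can be made to gain $d$ dimensions as soon as some invariant measure has entropy larger than the sum of its $d$ weakest contraction rates. This threshold is sharp. No conformality, linearity or domination is assumed. Under a Lyapunov gap, the exceptional maps have infinite codimension. This also proves Berger's conjecture on blenders for locally maximal basic sets of local diffeomorphisms.

## 1. Introduction

Let $f$ be a local diffeomorphism of a closed manifold $M$. A *basic set* $\Lambda$ is a compact, invariant, transitive, locally maximal hyperbolic set, for example a horseshoe. Let $s$ and $u$ be its stable and unstable dimensions. For $g$ close to $f$ in the $C^1$ topology, let $\Lambda_g$ be the continuation of $\Lambda$, and let $W^u_{loc}(\Lambda_g)$ be the union of its local unstable manifolds of a fixed small size.

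**Definition.** Let $1\le d\le s$. The set $\Lambda_g$ is a *$d$-blender* if there are a non-empty $C^1$-open set of embedded $(s-d)$-disks and a $C^1$-neighbourhood of $g$ such that each of these disks meets $W^u_{loc}(\Lambda_{\tilde g})$ for every $\tilde g$ in the neighbourhood.

For $d=s$ this says that $W^u_{loc}$ robustly contains an open set. Blenders were introduced by Bonatti and Díaz [BD].

For an ergodic measure $\mu$ on $\Lambda$, let $0>\chi_1(\mu)\ge\dots\ge\chi_s(\mu)$ be its stable Lyapunov exponents. Put
$$P_d(f,\Lambda)=\sup_\mu\ \big(h(\mu)+\chi_1(\mu)+\dots+\chi_d(\mu)\big).$$

### Previous results

* **Moreira and Silva [MS]** treat $d=1$. Consider a smooth horseshoe with a one-dimensional weak stable bundle and upper stable dimension larger than 1, that is, with $P_1>0$. They show that a $C^\infty$-small perturbation has a recurrent compact set, and hence is a 1-blender. They also indicate how to remove the assumption on the bundle.
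* **Avila, Crovisier and Wilkinson [ACW, Theorem C]** obtain $d$-blenders for general $d<s$ by $C^r$ perturbation, with $r<\infty$. Their horseshoe must be affine with constant linear part, and dominated. In our direction of time, its entropy must exceed $\sum_{i=1}^s|\chi_i|-|\chi_1|/2r$, which is nearly the largest possible value.
* **Berger** conjectured the following [Bi, Conjecture A]. Let $f$ be a $C^r$ local diffeomorphism, $r\ge2$, and let $m(Df)$ be the minimum of $\|Df\,v\|$ over unit vectors $v\in E^s$. If
$$h_{top}(f|\Lambda)>s\,|\log m(Df)|,\tag{1}$$
then $\Lambda_g$ is an $s$-blender for all $g$ near $f$ outside a set of infinite codimension. **Biebler [Bi]** proved that, on $\mathbb R^2$, the set $W^u_{loc}(\Lambda_g)$ has positive Lebesgue measure for prevalent $g$.

To my knowledge these are the strongest general criteria available. Explicit blenders with large centre appear, for example, in [BR]. Related density theorems for conformal Cantor sets are in [MY] and [AMZ].

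### New results

**Theorem A.** *Let $\Lambda$ be a basic set of a $C^r$ diffeomorphism $f$, with $2\le r\le\infty$, and let $1\le d\le s$.*

*(i) If $P_d(f,\Lambda)>0$, then among the $C^r$ diffeomorphisms $g$ in some $C^1$-neighbourhood of $f$, those for which $\Lambda_g$ is a $d$-blender form a $C^1$-open and $C^r$-dense set. For $r=\infty$ the same holds within the volume-preserving class and within the symplectic class.*

*(ii) If $P_d(f,\Lambda)<0$, then for every $g$ that is $C^1$-close to $f$, the set $W^u(\Lambda_g)$ has zero $(u+d)$-dimensional Hausdorff measure, and $\Lambda_g$ is not a $d$-blender.*

The critical case $P_d=0$ is not decided here.

**Theorem B.** *Let $\Lambda$ be a basic set of a $C^2$ local diffeomorphism $f$. Suppose that an ergodic measure $\mu$ on $\Lambda$ satisfies*
$$h(\mu)+\chi_1+\dots+\chi_d>0,\qquad\text{and either } d=s\text{ or }\chi_d>\chi_{d+1}.\tag{H}$$
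*Then $f$ has a $C^1$-neighbourhood $\mathcal N$ with the following property. Let $k\ge0$ and $1\le r\le\infty$. For an open and dense set of $C^r$ families $(g_\sigma)_{\sigma\in[0,1]^k}$ in $\mathcal N$, the set $\Lambda_{g_\sigma}$ is a $d$-blender for **every** $\sigma$. The same holds among $C^\infty$ families of volume-preserving, or of symplectic, diffeomorphisms.*

Thus the exceptional maps have *infinite codimension*: for every $k$, an open and dense set of $k$-parameter families avoids them. This strengthens [MS] even for $d=1$. As in [MS], our blenders come from recurrent compact sets (Remark 7).

By the variational principle, (1) implies (H) with $d=s$. This gives:

**Corollary C.** *Berger's conjecture holds in every dimension, with infinite codimension understood as above.*

Here basic sets are locally maximal, as is usual; the definition in [Bi] does not list this requirement. The proof of Theorem B only involves a neighbourhood of $\Lambda$, so it does not need $M$ to be compact.

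### Method

Recurrent compact sets, and their construction by many independent random translations, are due to Moreira and Yoccoz [MY]. Both [MY] and [MS] first use a Marstrand-type theorem to find a large candidate set. We need no such step. Our candidate is a single tiny ball, placed where the unperturbed system is *most concentrated* at the scale of the perturbation.

Maximality bounds the density of the randomly perturbed system at much finer scales. Over the chosen ball, the expected density is comparable to this bound, while each branch contributes an exponentially small fraction of it. So exponentially many independent branches must contribute, and the ball is covered with overwhelming probability. Only Jacobians enter this count, so conformality plays no role.

## 2. Elementary maps and graphs

Write $p=(z,x,y)\in\mathbb R^{s-d}\times\mathbb R^d\times\mathbb R^u=\mathbb R^m$. Let $|p|$ be the maximum of the three Euclidean norms, and let $B_r=\{|p|\le r\}$. We identify $t\in\mathbb R^d$ with $(0,t,0)$.

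Fix $0<\alpha<\beta\le\lambda<1$, $0<J<J_0$ and $\Theta>1$. A map $F=L+G$ of $\mathbb R^m$ is *elementary* if $L=\operatorname{diag}(L_1,L_2,L_3)$ satisfies
$$\|L^{\pm1}\|\le\Theta,\quad \|L_1\|\le\alpha,\quad \|L_2^{-1}\|\le\beta^{-1},\quad \|L_2\|,\|L_3^{-1}\|\le\lambda,\quad|\det L_2|\ge J_0,$$
and $\|G\|_{C^1}=\max(\sup|G|,\sup\|DG\|)\le\varepsilon$. Fix $\theta_0\in(\max(\lambda,\alpha/\beta),1)$ and put $\theta=\sqrt{\theta_0}$. The number $\varepsilon>0$ is small in terms of these constants only.

We use two kinds of graphs.

* An *ss-graph* is the graph $D$ of a $C^1$ map $z\mapsto(x_D(z),y_D(z))$ on $\mathbb R^{s-d}$, with slope at most $1/2$ and $|y_D|\le1$. Its *centre* is $c(D)=x_D(0)$. The distance between ss-graphs is the sup distance over $|z|\le1$. When $d=s$, ss-graphs are points.
* A *u-graph* is the graph $U$ of a $C^1$ map $y\mapsto(z_U(y),x_U(y))$ on $\mathbb R^u$, with slope at most $1/2$ and $|z_U|\le1$. We use the sup distance between u-graphs.

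Put $D_*=\mathbb R^{s-d}\times\{0\}\times\{0\}$ and $U_x=\{0\}\times\{x\}\times\mathbb R^u$. For small $\varepsilon$, the standard graph transform estimates give the following for each elementary $F$.

* $F$ is a diffeomorphism. For $a\ge1$ it maps each of the slabs $\{|z|\le a\}$ and $\{|x|\le a\}$ into itself, and $F^{-1}$ maps $\{|y|\le a\}$ into itself.
* $F$ maps u-graphs to u-graphs, and contracts their distance by the factor $\theta_0$.
* $F^{-1}$ maps ss-graphs to ss-graphs. The action of $DF^{-1}$ on their slopes is a $\theta_0$-contraction and is Lipschitz in $DF$.

Given $D$ and $U$, the system $z=z_U(y)$, $y=y_D(z)$ has a unique solution, by contraction. Hence there is a unique $\tau(D,U)\in\mathbb R^d$ such that $U+\tau(D,U)$ meets $D$, namely $\tau(D,U)=x_D(z)-x_U(y)$. The slope bounds give
$$|\tau(D,U)-\tau(D',U')|\le3\operatorname{dist}(D,D')+3\operatorname{dist}(U,U').\tag{2}$$

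**Lemma 1.** *Let $F$ be a composition of $l$ elementary maps, and let $D$ be an ss-graph. Then $\Psi(t)=c(F^{-1}(D-t))$ is a $C^1$ diffeomorphism of $\mathbb R^d$, with inverse $x\mapsto\tau(D,FU_x)$. The inverse is 1-Lipschitz, and $|\det D\Psi|\le J^{-l}$.*

*Proof.* We have $\Psi(t)=x$ exactly when $FU_x+t$ meets $D$. This identifies the inverse, which is $C^1$ by the implicit function theorem.

Write $F=F_l\circ\dots\circ F_1$. Let $p_0,\dots,p_l$ be the orbit with $p_0\in U_x$ and $p_l\in D-t$. Let $E_i$ be the sum of the tangent spaces at $p_i$ to the corresponding image of $U_x$ and preimage of $D-t$. The slope bounds show that $E_i$ is complementary to $\mathbb R^d$, and that the projection $\pi_i$ onto $\mathbb R^d$ along $E_i$ has norm at most 3.

Since $DF_i(E_{i-1})=E_i$, differentiating the intersection condition gives
$$-D\Psi^{-1}(x)=\pi_l\,DF|_{\mathbb R^d}=(\pi_lDF_l|_{\mathbb R^d})\cdots(\pi_1DF_1|_{\mathbb R^d}).$$
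Each factor is within $3\varepsilon$ of the corresponding $L_2$. So it has norm at most 1 and determinant of modulus at least $J$. ∎

**Lemma 2.** *For $1\le i\le l$, let $F_i,\tilde F_i$ be elementary maps with $\operatorname{Lip}(DF_i)\le C_0$ and $\|F_i-\tilde F_i\|_{C^1}\le\eta_i$. Let $D$ and $\tilde D$ be preimages of any two ss-graphs under $F_l\circ\dots\circ F_1$ and $\tilde F_l\circ\dots\circ\tilde F_1$ respectively. Then*
$$\operatorname{dist}(D,\tilde D)\le C\Big(|c(D)-c(\tilde D)|+\sum_i\theta^i\eta_i+\theta^l\Big),$$
*where $C$ depends only on $C_0$ and the fixed constants.*

*Proof.* Put $E=\sum\theta^i\eta_i+\theta^l$. Fix $z$, and follow the points of $D$ and $\tilde D$ above $z$ under their respective maps. Let $a_i$ and $b_i$ be the norms of the $(z,x)$-part and the $y$-part of their difference at time $i$. Put $\Delta_i=\max(a_i,b_i)$. Then $a_0=|x_D(z)-x_{\tilde D}(z)|$, $b_l\le2$, and
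$$a_i\le\lambda a_{i-1}+\varepsilon\Delta_{i-1}+\eta_i,\qquad b_{i-1}\le\lambda b_i+\varepsilon\Delta_{i-1}+\eta_i.$$

Let $w_i=a_0+\sum_j\theta_0^{|i-j|}\eta_j+\theta_0^{l-i}$. Consecutive weights have ratio in $[\theta_0,\theta_0^{-1}]$. So $T=\max_i\Delta_i/w_i$ satisfies
$$T\le\max\big(2,\ ((\lambda+\varepsilon)T+1)/\theta_0\big).$$
Since $\lambda+\varepsilon<\theta_0$, we get $\Delta_i\le Cw_i$. In particular $b_0\le C(a_0+E)$.

Let $e_i$ be the norm of the difference of the slopes of the two image graphs at these points. Then $e_l\le1$ and $e_{i-1}\le\theta_0e_i+C(\Delta_{i-1}+\eta_i)$. Summing gives $e_0\le C(a_0+E)$. Thus the derivative of $x_D-x_{\tilde D}$ is bounded by $C(|x_D-x_{\tilde D}|+E)$. Gronwall's inequality along rays from $z=0$ finishes the proof. ∎

## 3. The random covering theorem

Fix $\gamma,\kappa,C_0>0$. For a large integer $n$ put
$$N=\lceil e^{\gamma n}J^{-n}\rceil,\qquad\delta=e^{-\kappa n},\qquad\rho=e^{-n^3}.$$
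Let $\mathcal A$ be an alphabet of $nN$ letters. For each $b\in\mathcal A$, let $F_b$ be a composition of $n$ elementary maps, each with $\|G\|_{C^1}\le\varepsilon/2$ and $\operatorname{Lip}(DG)\le C_0$.

Let $\varpi$ be the probability measure on $\{t\in\mathbb R^d:|t|\le n^2\delta\}$ with density proportional to $e^{-|t|/\delta}$. Let $(\xi_b)_{b\in\mathcal A}$ be independent with law $\varpi$, and put $F^\xi_b=F_b+\xi_b$.

A system $(\tilde F_b)$ is *$\xi$-close* if $\tilde F_b=\psi_b\circ F_b$ with $\|\psi_b-\mathrm{id}-\xi_b\|_{C^1}\le\rho$. We absorb $\psi_b$, or a small translation, into the last elementary factor of $F_b$. That factor remains elementary for large $n$.

For a word $w=b_1\dots b_j$ put $F_w=F_{b_1}\circ\dots\circ F_{b_j}$. Define $F_w^\xi$ and $\tilde F_w$ in the same way.

**Proposition 3.** *For all large $n$, uniformly in the system $(F_b)$, there are a non-empty word $v$ and a closed ball $K\subset\{x\in\mathbb R^d:|x|\le3\}$ such that the following holds with probability at least $1-\exp(-e^{\gamma n/4})$.*

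*Let $\tilde F$ be any $\xi$-close system. Let $\mathcal D(\tilde F)$ be the set of graphs $\tilde F_h^{-1}(D')$ with centre in $K$, where $D'$ is an ss-graph and $h$ is a word of length at least $n^3$ ending with $v$. Then for each $D\in\mathcal D(\tilde F)$ there is a word $w$ ending with $v$ such that $c(\tilde F_w^{-1}D)\in\operatorname{int}K$. In particular $\tilde F_w^{-1}D\in\mathcal D(\tilde F)$.*

*Proof.* Constants $C,c>0$ may depend on $\gamma,\kappa,C_0$, but not on $n$ or on the system.

**Step 1: leaves.** A *leaf* with *history* $b_1\dots b_l$ is a graph
$$\big((F_{b_1}+t_1)\circ\dots\circ(F_{b_l}+t_l)\big)^{-1}(D'),$$
where $l\ge n^3$, $|t_i|\le2n^2\delta$ and $D'$ is an ss-graph. The class of leaves does not depend on $\xi$. It has two properties.

**(a)** *There is a set $\mathcal L$ of at most $e^{Cn^6}$ leaves that is $C\rho$-dense among the leaves with $|c(D)|\le5$.*

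Indeed, suppose that two leaves have the same last $n^3$ letters, and that the corresponding $t_i$ and the centres agree up to $\rho$. By Lemma 2 they are $C\rho$-close. At this precision there are at most $e^{Cn^6}$ choices of these data.

**(b)** *Let $D$ be a leaf, $b\in\mathcal A$, $|t|\le n^2\delta$ and $\rho\le r\le\delta$. There are at most $4^dJ^{-n}$ leaves $D_i$ such that every u-graph $U$ with $|\tau(D,F_bU)-t|\le r$ satisfies $|\tau(D_i,U)|\le Cr$ for some $i$.*

For $t'$ in the closed ball $B(t,r)$, the graph $D^{t'}=F_b^{-1}(D-t')$ is a leaf. Its centre is $\Psi(t')$, with $\Psi$ as in Lemma 1. Choose $t_i\in B(t,r)$ so that the points $\Psi(t_i)$ form a maximal $r$-separated subset of $\Psi(B(t,r))$. Put $D_i=D^{t_i}$.

The open balls $B(\Psi(t_i),r/2)$ are disjoint. They lie in $\Psi(B(t,2r))$, because $\Psi^{-1}$ is 1-Lipschitz. Comparing volumes bounds their number by $4^dJ^{-n}$.

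If $t'=\tau(D,F_bU)$ lies in $B(t,r)$, then $U$ meets $D^{t'}$. By Lemma 2, $D^{t'}$ is $Cr$-close to some $D_i$. Now (2) gives (b).

**Step 2: the choice of $v$ and $K$.** Split $\mathcal A$ into $n$ sets $\mathcal A_j$, $j\in\mathbb Z/n$, of $N$ letters each. Fix an integer $R\ge2$ with $\theta^R\le e^{-\kappa}$. For $v\in\mathcal A^R$ and $x\in\mathbb R^d$, let $D(v,x)$ be the graph of the form $F_v^{-1}(D_*-t)$ with centre $x$. It exists by Lemma 1. Define
$$q_j(D)=N^{-R}\sum_{w\in\mathcal A_j\times\dots\times\mathcal A_{j+R-1}}e^{-|\tau(D,F_wU_0)|/\delta},\qquad Q=\sup_{j,v,x}\,q_j(D(v,x)).$$

Any u-graph $U$ meets some $D(v,x)$: take $t=\tau(D_*,F_vU)$. Hence $Q\ge N^{-R}\ge e^{-Cn}$. After a cyclic relabelling of the $\mathcal A_j$, choose $v$ and $x_0$ with
$$q_1(D(v,x_0))\ge Q/2.$$
Some term of this sum has $|\tau|\le Cn\delta$, and $F_wU_0\subset\{|x|\le1\}$. So $|x_0|\le2$. Let $K$ be the closed ball of radius $\delta$ about $x_0$.

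Call a leaf *marked* if it is within distance $\delta$ of a leaf whose history ends with $v$ and whose centre lies in $K$.

**(c)** *Every leaf has $q_j(D)\le CQ$ for all $j$. Every marked leaf has $q_1(D)\ge cQ$.*

To see this, let $v'$ be the last $R$ letters of the history of a leaf $D$. The translations defining $D$ occur only at the elementary times $n,2n,\dots$. So Lemma 2 gives
$$\operatorname{dist}\big(D,D(v',c(D))\big)\le C(n^2\delta\,\theta^n+\theta^{nR})\le C\delta.$$
It also gives $\operatorname{dist}(D(v,x),D(v,x_0))\le C\delta$ for $x\in K$. By (2), moving $D$ by $C\delta$ changes $q_j(D)$ by a bounded factor. This proves (c).

**Step 3: random measures.** Fix $\xi$. For $1\le j\le n$, let $\nu_j$ be the law of the u-graph $F^\xi_{b_j\dots b_nv}(U_x)$, where the $b_i\in\mathcal A_i$ and $x\in B(x_0,\delta/2)$ are independent and uniform. Put
$$m_j(D,r)=\nu_j\{U:|\tau(D,U)|\le r\}.$$
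The measure $\nu_j$ depends only on those $\xi_b$ for which $b$ lies in $\mathcal A_j\cup\dots\cup\mathcal A_n$ or occurs in $v$. For $j\le n-R$ we have
$$m_j(D,r)=\frac1N\sum_{b\in\mathcal A_j}Y_b(\xi_b),\qquad Y_b(t)=\nu_{j+1}\{U:|\tau(D,F_bU)-t|\le r\}.\tag{3}$$

For $0<r\le\delta$ and $\tau\in\mathbb R^d$, the form of $\varpi$ gives
$$c\,(r/\delta)^d\big(e^{-|\tau|/\delta}-e^{1-n^2}\big)\le\varpi(B(\tau,r))\le C(r/\delta)^de^{-|\tau|/\delta}.$$
By contraction of u-graphs, $F_{b_j}F^\xi_{b_{j+1}\dots b_nv}(U_x)$ is within $C(n^2\delta\theta^n+\theta^{nR})\le C\delta$ of $F_{b_j\dots b_{j+R-1}}(U_0)$. Fubini's theorem and (2) therefore give, for every $\xi$,
$$c\,(r/\delta)^d\big(q_j(D)-Ce^{-n^2}\big)\le\frac1N\sum_{b\in\mathcal A_j}\int Y_b\,d\varpi\le C(r/\delta)^dq_j(D).\tag{4}$$

**Step 4: upper bounds at a fine scale.** Put $j_*=n-R+1$. For large constants $A_0,A_1,A_2$ and $1\le j\le j_*$, define
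$$\rho_j=A_0^j\rho,\qquad H_j=\max\big(A_1Q\delta^{-d},\ e^{A_2n-\gamma n(j_*-j)/2}\big).$$
Then $H_{j+1}\le e^{\gamma n/2}H_j$. For large $n$ we have $2\rho_j\le\delta$, and also $H_1=A_1Q\delta^{-d}$ because $Q\ge e^{-Cn}$. Let $\mathcal E_j$ be the event
$$m_j(D,2\rho_j)\le H_j\rho_j^d\quad\text{for all }D\in\mathcal L.$$

If $A_0$ is large, then $\mathcal E_j$ implies
$$m_j(D,\rho_j)\le H_j\rho_j^d\quad\text{for every leaf }D.\tag{5}$$
For $|c(D)|\le5$ this follows from (a) and (2). For $|c(D)|>5$ the left side vanishes, since $\nu_j$ is carried by graphs in $\{|x|\le3\}$.

The words defining $\nu_{j_*}$ have $2R$ letters. By Lemma 1, $m_{j_*}(D,r)\le J^{-2Rn}(2r/\delta)^d$. So $\mathcal E_{j_*}$ always holds if $A_2$ is large.

Now let $1\le j<j_*$. Call $b\in\mathcal A_j$ *free* if it does not occur in $v$. Condition on all the $\xi_b$ other than the free ones. This determines $\nu_{j+1}$ and whether $\mathcal E_{j+1}$ holds. Assume that it does. Fix $D\in\mathcal L$, take $r=2\rho_j$ in (3), and put
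$$X_b(t)=\frac{Y_b(t)}{NH_j\rho_j^d},\qquad S=e^{\gamma n/3}.$$
For $A_0$ large, (b) and (5) at level $j+1$ give, for all $|t|\le n^2\delta$,
$$0\le X_b(t)\le\frac{4^dJ^{-n}H_{j+1}\rho_{j+1}^d}{NH_j\rho_j^d}\le(4A_0)^de^{-\gamma n/2}\le\frac1S.\tag{6}$$
For $A_1$ large, (4) and (c) give $\sum_b\int X_b\,d\varpi\le1/8$.

The free variables $X_b(\xi_b)$ are conditionally independent. Since $e^a\le1+2a$ on $[0,1]$, Markov's inequality gives
$$\mathbb P\Big(\sum_{b\text{ free}}X_b(\xi_b)>\tfrac12\Big)\le e^{-S/2}\prod_{b\text{ free}}\Big(1+2S\int X_b\,d\varpi\Big)\le e^{-S/4}.$$
The other letters of $\mathcal A_j$ contribute at most $R/S\le1/2$. A union bound over $\mathcal L$ gives
$$\mathbb P(\mathcal E_{j+1}\setminus\mathcal E_j)\le e^{Cn^6-S/4}.\tag{7}$$

**Step 5: marked leaves are hit.** Keep this conditioning with $j=1$, assume $\mathcal E_2$, and let $D\in\mathcal L$ be marked. Since $H_1=A_1Q\delta^{-d}$ and $Q\ge e^{-Cn}$, the lower bounds in (4) and (c) give
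$$\sum_{b\in\mathcal A_1}\int X_b\,d\varpi\ge c.$$
By (6), each free letter satisfies $\mathbb P(X_b(\xi_b)>0)\ge S\int X_b\,d\varpi$. Independence gives
$$\mathbb P\big(m_1(D,2\rho_1)=0\big)\le\exp\Big(-S\sum_{b\text{ free}}\int X_b\,d\varpi\Big)\le e^{R-cS}.$$

Combine this with (7) and a union bound over $\mathcal L$. Outside an event of probability at most $ne^{Cn^6-cS}\le\exp(-e^{\gamma n/4})$, we obtain
$$m_1(D,2\rho_1)>0\quad\text{for every marked }D\in\mathcal L.\tag{8}$$

**Step 6: conclusion.** Assume (8). Let $\tilde F$ be $\xi$-close, and let $D=\tilde F_h^{-1}(D')\in\mathcal D(\tilde F)$. By Lemma 2, $D$ is $C\rho$-close to the leaf $(F_h^\xi)^{-1}(D_*-t)$ with the same centre. Hence it is $C\rho$-close to a marked element of $\mathcal L$.

By (8) and (2), there are $w=b_1\dots b_nv$ and $x\in B(x_0,\delta/2)$ with $|\tau(D,F^\xi_wU_x)|\le C\rho$. So there are $p\in U_x$ and $q\in D$ with $|F_w^\xi(p)-q|\le C\rho$.

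The word $w$ involves $n(n+R)$ elementary maps, so $|\tilde F_w^{-1}(q)-p|\le e^{Cn^2}\rho$. The graph $\tilde F_w^{-1}D$ has slope at most $1/2$. Its centre is therefore within $2e^{Cn^2}\rho<\delta/2$ of $x$, and lies in $\operatorname{int}K$. ∎

**Corollary 4.** *On the event of Proposition 3, every $D\in\mathcal D(\tilde F)$ contains a point $q$ with $|z|\le1$ whose backward orbit along some infinite word stays in $B_3$ at all elementary times. Its forward orbit through the last letter of $v$ also stays in $B_3$.*

*Proof.* Iterate the proposition to obtain successive preimages of $D$ in $\mathcal D(\tilde F)$. Push forward to $D$ the point with $z=0$ of the $j$-th preimage. Along this orbit $|z|\le1$ and $|x|\le3$, by invariance of the slabs. Also $|y|\le1$, because the orbit lies on ss-graphs. Let $q$ be a limit point of the endpoints as $j\to\infty$. The same two reasons bound the forward orbit. ∎

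## 4. Extracting the system from the dynamics

Assume (H). By shadowing and local maximality, $\Lambda$ has an open neighbourhood $V$ with the following property. For all $g$ that are $C^1$-close to $f$, every point with a backward $g$-orbit in $V$ lies in $W^u_{loc}(\Lambda_g)$.

The next lemma is a version of Katok's horseshoe construction.

**Lemma 5.** *There are constants as in Section 2, a $C^1$-neighbourhood $\mathcal N$ of $f$, a finite set $A$, an integer $\ell$, and smooth charts $\Phi_{a,i}:B_{7\Theta}\to M$ for $a\in A$ and $0\le i\le\ell$, with the following properties. The charts $\Phi_{a,0}=\Phi_{a,\ell}=\Phi$ do not depend on $a$. The sets $\Phi_{a,i}(B_5)$, called boxes, lie in $V$. Moreover:*

1. *For $g\in\mathcal N$ there are elementary maps $F_{a,i}$, with $\|G\|_{C^1}\le\varepsilon/2$, such that $g\circ\Phi_{a,i-1}=\Phi_{a,i}\circ F_{a,i}$ on $B_5$. Outside $B_6$ they are linear and independent of $g$. They vary smoothly in smooth families.*
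2. *If $a\ne a'$, then for some $0\le i<\ell$ no box meets both $\Phi_{a,i}(B_5)$ and $\Phi_{a',i}(B_5)$.*
3. *$|A|J^\ell>1$.*

*Proof.* Use a finite atlas and translations to choose, measurably in $x\in M$, a chart $\varphi_x$ of uniform size with $\varphi_x(0)=x$. If a volume or symplectic form is given, take an atlas in which it has constant coefficients.

Pass to the natural extension $(\hat f,\hat\mu)$ and fix a small $\eta>0$. We use the Oseledets–Pesin reduction theorem and the tempering lemma [KH, §S.2]. They give measurable matrices $T(\hat x)$ and a measurable function $b(\hat x)\ge\|T(\hat x)^{\pm1}\|$ with two properties:

* $T$ conjugates $Df$ to a block diagonal cocycle, in which the block of exponent $\chi$ has singular values in $[e^{\chi-\eta},e^{\chi+\eta}]$;
* $e^{-\eta}\le b(\hat f\hat x)/b(\hat x)\le e^\eta$.

Put $\Phi_{\hat x}(p)=\varphi_x(r_0\,b(\hat x)^{-3}T(\hat x)p)$. In these charts the derivative of $f$ at $0$ satisfies the same bounds with $4\eta$ in place of $\eta$. Its second derivative is $O(r_0)$.

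Group the blocks into those of $\chi_{d+1},\dots,\chi_s$, those of $\chi_1,\dots,\chi_d$, and the unstable ones. By (H), for small $\eta$ the linear parts satisfy the conditions of Section 2, with constants such that $-\log J<h(\mu)$. This fixes $\varepsilon$.

Choose $h'$ with $-\log J<h'<h(\mu)$. By the Brin–Katok theorem [BK], there are $\varepsilon_0>0$, $\ell_0$ and a set $\Gamma_0$ of positive measure such that Bowen $(\ell,\varepsilon_0)$-balls centred in $\Gamma_0$ have measure at most $e^{-h'\ell}$ for $\ell\ge\ell_0$. Take $r_0$ so small that the nonlinear parts are much smaller than $\varepsilon$, and that all chart images lie in $V$ and have diameter below $\varepsilon_0/20$.

By separability, there is a set $\Gamma$ of positive $\hat\mu$-measure, lying over $\Gamma_0$, on which all $\Phi_{\hat x}$ are as $C^1$-close as we wish to one such chart $\Phi$. By ergodicity,
$$\hat\mu(\Gamma\cap\hat f^{-\ell}\Gamma)\ge\hat\mu(\Gamma)^2/2$$
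for arbitrarily large $\ell$. For such $\ell$, a maximal $(\ell,\varepsilon_0)$-separated subset of the projection of this intersection has at least $e^{h'\ell}\hat\mu(\Gamma)^2/2>J^{-\ell}$ points. Index it by $A$ and choose lifts $\hat x_a\in\Gamma\cap\hat f^{-\ell}\Gamma$. Put $\Phi_{a,i}=\Phi_{\hat f^i\hat x_a}$ for $0<i<\ell$. Items 2 and 3 follow.

For item 1, fix a smooth cutoff $\zeta$ equal to 1 on $B_5$ and supported in $B_6$. With $L$ the linear part found above at $\hat f^{i-1}\hat x_a$, put
$$F_{a,i}=L+\zeta\cdot(\Phi_{a,i}^{-1}\circ g\circ\Phi_{a,i-1}-L).$$
This satisfies item 1 for all $g$ that are $C^1$-close to $f$. ∎

A *string* is a sequence of letters of $A$, read in time order. A string $b$ with $n/\ell$ letters has *duration* $n$. It determines a sequence of boxes and, for $g\in\mathcal N$, a sequence of $n$ elementary maps. Let $F_b^i$ be the composition of the first $i$ of these maps, and let $F_b=F_b^n$. Put
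$$X[b]=\Phi\big(\{p:F_b^i(p)\in B_5\text{ for }0\le i\le n\}\big).$$
This set is compact, and $g^i$ maps it into the $i$-th box of $b$.

To perturb the maps $F_b$ independently, we need orbits to avoid all the sets $X[b]$ at intermediate times.

**Lemma 6.** *After shrinking $\mathcal N$, there is $\gamma>0$ with the following property. For every large multiple $n$ of $\ell$, there is a set $\mathcal A$ of $n\lceil e^{\gamma n}J^{-n}\rceil$ strings of duration $n$ such that, for all $g\in\mathcal N$, the sets $X[b]$ with $b\in\mathcal A$ are pairwise disjoint, and*
$$g^i(X[b'b''])\cap X[b]=\emptyset\qquad(b,b',b''\in\mathcal A,\ 0<i<n).$$

*Proof.* Disjointness follows from Lemma 5(2).

*Shifts smaller than $\ell$.* Since $|A|\ge2$, there is an infinite string $\mathbf a=a_1a_2\dots$ that is not eventually periodic. Take $g=f$, and let $X[\mathbf a]$ be the intersection of the sets $X[\cdot]$ over its prefixes.

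Any two points of $X[\mathbf a]$ are forward asymptotic. Indeed, in the charts their difference is bounded, so it never enters the invariant expanding cone $\{|y|>|(z,x)|\}$. Outside that cone it contracts.

Suppose that $p$ and $f^ip$ both lie in $X[\mathbf a]$, with $i\ge1$. Then $\operatorname{dist}(f^tp,f^{t+i}p)\to0$, and hence $\operatorname{dist}(f^tp,f^{t+i\ell}p)\to0$. By Lemma 5(2), $a_{j+i}=a_j$ for large $j$, a contradiction. By compactness, some finite prefix $w_0$ of $\mathbf a$ satisfies
$$g^i(X[w_0])\cap X[w_0]=\emptyset\qquad(0<i<\ell)\tag{9}$$
for $g=f$, and then for all nearby $g$. Shrink $\mathcal N$ accordingly.

*Larger shifts.* Put $j=\lfloor\sqrt n\rfloor$. Choose uniformly a string $b$ of duration $n$ beginning with $w_0$. Call $i\in[\ell,n-j\ell]$ *bad* if the $t$-th box of $b$ meets its $(t+i)$-th box for all $0\le t<j\ell$.

If $i$ is bad, Lemma 5(2) shows that each of the first $j$ letters of $b$ is determined by the letters after it. So a given $i$ is bad with probability at most $|A|^{|w_0|-j}$. For large $n$, at least half of the strings have no bad $i$. Among these, at least $\frac12|A|^{n/\ell-j}$ share the same prefix $w_1$ of $j$ letters. If $e^{2\gamma\ell}=|A|J^\ell$, there are enough of them to form $\mathcal A$.

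By (9) and the absence of bad shifts,
$$g^i(X[b])\cap X[w_1]=\emptyset\qquad(b\in\mathcal A,\ 0<i\le n-j\ell).\tag{10}$$
This proves the lemma for $i\le n-j\ell$.

Finally, suppose that $n-j\ell<i<n$, $p\in X[b'b'']$ and $g^ip\in X[b]$. Then $g^{n-i}(g^ip)\in X[b'']\subset X[w_1]$. This contradicts (10), since $n-i<j\ell\le n-j\ell$. ∎

## 5. Proof of Theorem B

Being a $d$-blender is a $C^1$-open condition and $[0,1]^k$ is compact. This gives openness. For density, it suffices to start from a $C^\infty$ family $(f_\sigma)$ in $\mathcal N$ and, for each finite $r$, to find a smooth perturbation that is $C^r$-small.

Take $n$ and $\mathcal A$ from Lemma 6. The maps $F_b=F_{b,\sigma}$ satisfy the hypotheses of Section 3 uniformly in $\sigma$. In this section the constants $C$ may depend on $r$ and on the family, but not on $n$ or $\kappa$. We first choose $\kappa$ larger than all of them, and then take $n$ large.

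**Choice of $\xi$.** Take a $\rho^2$-dense subset of $[0,1]^k$ with at most $e^{Cn^3}$ points. By Proposition 3 and a union bound, a single $\xi$ satisfies the conclusion of that proposition at every parameter $\sigma'$ in this subset. The word $v$ and the ball $K$ may depend on $\sigma'$. Fix this $\xi$.

**The perturbation.** Let $\zeta_0$ be a smooth cutoff equal to 1 on $B_4$ and supported in $\operatorname{int}B_5$. Put $\zeta_b=\prod_{i=0}^n\zeta_0\circ F_b^i$. Define $H_\sigma$ to be the identity outside the disjoint sets $X[b]$. On $X[b]$ define it, in the chart $\Phi$, by
$$H_\sigma(p)=F_b^{-1}\big(F_b(p)+\zeta_b(p)\,\xi_b\big).$$

The derivatives of $F_b^{\pm1}$ and $\zeta_b$ in $(\sigma,p)$, up to order $r+1$, are bounded by $e^{Cn}$. So $(H_\sigma)$ is within $e^{Cn}n^2\delta$ of the identity in the $C^r$ norm. Hence the family $g_\sigma=f_\sigma\circ H_\sigma$ tends to $(f_\sigma)$ in $C^r$ as $n\to\infty$.

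Fix $\sigma$ and write $g=g_\sigma$. Call $p$ *$b$-regular* if, for some $b'\in\mathcal A$, we have $F^i_{bb'}(p)\in B_{7/2}$ for $0\le i\le2n$. Here $bb'$ is the concatenated string, in time order.

For such $p$ we have $\zeta_b(p)=1$. Since $e^{Cn}n^2\delta$ is small, we also have $H_\sigma(\Phi p)\in X[bb']$. By Lemma 6, the next $n-1$ iterates of this point under $f_\sigma$ avoid the support of $H_\sigma$. Thus
$$g^n(\Phi p)=\Phi(F_b(p)+\xi_b)\qquad\text{for $b$-regular }p,\tag{11}$$
and the intermediate iterates lie in boxes.

**The conservative cases.** Suppose that the family preserves a volume or symplectic form $\omega$, which is constant in the chart $\Phi$. Let $\vartheta_b$ be the standard primitive, with linear coefficients, of the constant form $\iota_{\xi_b}\omega$. Define $H_\sigma$ instead as the time-one map of the vector field $Z$ given on $X[b]$ by
$$\iota_Z\omega=\mathrm d(\zeta_b\,F_b^*\vartheta_b),$$
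and equal to zero elsewhere. This map preserves $\omega$ and satisfies the same size estimate. On $X[b]$ the map $F_b$ preserves $\omega$. So $Z=F_b^*\xi_b$ on the $e^{-Cn}$-neighbourhood of each $b$-regular point, and (11) still holds.

**Nearby maps.** For $\tilde g$ that is $C^1$-close to $g$, define
$$\tilde F_b=F_{b,\sigma}+\xi_b+\zeta_b\cdot\big(\Phi^{-1}\tilde g^n\Phi-\Phi^{-1}g^n\Phi\big).$$
This is well defined, because $g^n$ and $\tilde g^n$ map $X[b]$ close to $\Phi(B_5)$. With $n$ fixed, the last term tends to zero in $C^1$ as $\tilde g\to g$.

Choose $\sigma'$ in our finite set with $|\sigma-\sigma'|\le\rho^2$. Then $\|F_{b,\sigma}-F_{b,\sigma'}\|_{C^1}\le e^{Cn}\rho^2$. So, for $\tilde g$ close enough to $g$, the system $\tilde F$ is $\xi$-close with respect to $(F_{b,\sigma'})$.

By (11), $\tilde g^n(\Phi p)=\Phi(\tilde F_bp)$ at every $b$-regular $p$. For $\tilde g$ close enough to $g$, the intermediate iterates lie in $V$.

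Let $D\in\mathcal D(\tilde F)$. Corollary 4 gives $q_0\in D$ with $|z|\le1$, and points $q_j=\tilde F_{b_j}^{-1}(q_{j-1})$ for $j\ge1$. Let $b_0$ be the last letter of $v$. The perturbed elementary orbit of $q_j$ through $b_j$ and then $b_{j-1}$ stays in $B_3$. The unperturbed orbit is within $e^{Cn}n^2\delta<1/2$ of it, so $q_j$ is $b_j$-regular. Hence $\Phi(q_0)$ has a backward $\tilde g$-orbit in $V$. We have shown that
$$\Phi\big(D\cap B_3\cap\{|z|\le1\}\big)\ \text{ meets }\ W^u_{loc}(\Lambda_{\tilde g})\quad\text{for all }D\in\mathcal D(\tilde F).\tag{12}$$

**An open set of disks.** Fix a word $h$ of length $n^3$ ending with $v$. At the parameter $\sigma$, let $D_0=(F^\xi_h)^{-1}(D_*-t)$, with $t$ chosen so that $c(D_0)$ is the centre of $K$.

Let $\Delta$ be a disk that is $C^1$-close to $\Phi(D_0\cap\{|z|\le2\})$. Using a cutoff, extend $\Phi^{-1}(\Delta)\cap\{|z|\le1\}$ to a graph $D$ that is $C^1$-close to $D_0$ and equal to it for $|z|\ge3/2$.

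If $\Delta$ is close enough to the model disk and $\tilde g$ is close enough to $g$, then $\tilde F_h(D)$ is a compactly supported, $C^1$-small perturbation of the flat plane $D_*-t$. So it is an ss-graph. Also $c(D)\in K$. Hence $D\in\mathcal D(\tilde F)$, and by (12) the disk $\Delta$ meets $W^u_{loc}(\Lambda_{\tilde g})$.

Thus $\Lambda_{g_\sigma}$ is a $d$-blender for every $\sigma$. ∎

**Remark 7.** Suppose that $g$ is a diffeomorphism. The bounded bi-infinite orbits of the system $F^\xi$ form a horseshoe for $g^n$ inside $\Lambda_g$, with a $d$-dimensional weak stable bundle. Its strong stable manifolds are ss-graphs, and $c(D)$ is the coordinate of their intersection with the wall $\{z=0\}$. Proposition 3 says that the product of $K$ with the cylinder of stable leaves determined by $v$ is a recurrent compact set for this horseshoe. This is the criterion of [MS] with a $d$-dimensional centre.

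## 6. Proof of Theorem A

### Part (i)

We use two results of [ACW].

* *Katok approximation* (Theorem 3.3 there). Let $\mu$ be an ergodic hyperbolic measure of a $C^2$ diffeomorphism, and let $\eta>0$. There is a horseshoe $\eta$-close to $\operatorname{supp}\mu$ with entropy larger than $h(\mu)-\eta$. It has a dominated splitting with the dimensions of the Oseledets splitting of $\mu$. For some iterate, the growth rate of every vector in each bundle is within $\eta$ of the corresponding exponent.
* *Diagonalization* (Theorem 3.2 there). Let $\Lambda'$ be a horseshoe of a $C^r$ diffeomorphism, and let $\eta>0$. An arbitrarily $C^r$-small perturbation has a horseshoe, arbitrarily close to $\Lambda'$, with entropy larger than $h_{top}(\Lambda')-\eta$ and with a dominated splitting into line bundles. The perturbation can be chosen to preserve an invariant volume or symplectic form.

Choose an ergodic $\mu$ and $\eta>0$ with
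$$h(\mu)+\chi_1+\dots+\chi_d>(2d+2)\eta.$$
For small $\eta$, the first result gives a horseshoe $\Lambda'$, contained in $\Lambda$ by local maximality. For every $g$ in some $C^1$-neighbourhood $\mathcal U$ of $f$, the continuation $\Lambda'_g$ has entropy larger than $h(\mu)-\eta$, and the exponents of all its ergodic measures are within $2\eta$ of those of $\mu$.

Let $g\in\mathcal U$ be $C^r$. The second result gives $g'$ arbitrarily $C^r$-close to $g$, and a horseshoe $\Lambda''\subset\Lambda'_{g'}$. This horseshoe has entropy larger than $h(\mu)-2\eta$ and a dominated splitting into lines. If $r=\infty$, apply the result with a large finite order and then smooth $g'$, using [Z] in the conservative cases. The stated properties persist under this smoothing.

The measure of maximal entropy of $\Lambda''$ has simple Lyapunov spectrum, so it satisfies (H) by the choice of $\eta$. Theorem B with $k=0$ gives $d$-blenders arbitrarily $C^r$-close to $g'$. Openness holds by definition. ∎

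### Part (ii)

We use a covering argument in the manner of Douady and Oesterlé [DO]. Let $a_1(x)\ge\dots\ge a_s(x)$ be the singular values of $Df^N|E^s_x$, and put $\phi_N=a_1\cdots a_d$.

By the subadditive variational principle [CFH], $P_d$ is the subadditive pressure of the sequence $(\log\phi_N)$. Since $f|\Lambda$ is expansive, its entropy function is upper semicontinuous. In that case this pressure equals $\lim_N\frac1NP_{top}(f^N|\Lambda,\log\phi_N)$, by [BCH, §2].

Let $C_*$ be the constant appearing below, which depends only on $\dim M$. Choose $N$ such that $a_1<1$ on $\Lambda$ and
$$P_{top}(f^N|\Lambda,\log\phi_N)+\log C_*<0.\tag{13}$$
Both conditions persist under $C^1$-small perturbations, by structural stability and continuity of the pressure. So it suffices to deduce the conclusion for $f$ from these conditions, using only $C^1$ regularity.

**Covering slices.** Take $\eta>0$ small in terms of $N$. For $x\in\Lambda$ and $k\ge1$ put $x_j=f^{jN}x$, and define
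$$r_x=\prod_{j<k}a_d(x_j),\qquad Z_x=\{f^{kN}p:\operatorname{dist}(f^ip,f^ix)\le3\eta\text{ for }0\le i\le kN\}.$$
In exponential coordinates at $x_k$, slice $Z_x$ by planes parallel to $E^s$. By the graph transform, the backward images of a slice lie in graphs over $E^s$ whose slopes tend to zero with $\eta$. Between these graphs, $f^N$ has derivative within $\min_\Lambda a_s$ of $Df^N|E^s_{x_j}$.

So $f^N$ maps a subset of diameter $r$ of the $j$-th graph into a box with sides at most $4a_i(x_j)r$, $1\le i\le s$. This box can be cut into at most $C_*\phi_N(x_j)/a_d(x_j)^d$ sets of diameter at most $a_d(x_j)r$. By induction, each slice of $Z_x$ is covered by at most
$$C_*^k\,r_x^{-d}\prod_{j<k}\phi_N(x_j)$$
sets of diameter at most $r_x$.

**Covering the unstable set.** Let $E_k$ be a maximal $(kN+1,\eta)$-separated subset of $\Lambda$. For each $y\in\Lambda$ there is $x\in E_k$ with $W^u_{2\eta}(y)\subset Z_x$. These unstable manifolds are uniformly Lipschitz graphs over $E^u$. Hence, for large $k$, every point of $W^u_\eta(y)$ is within $O(r_x)$ of one of $O(r_x^{-u})$ fixed slices of $Z_x$.

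We obtain a cover of $W^u_\eta(\Lambda)$ whose mesh tends to zero as $k\to\infty$, and for which
$$\sum\operatorname{diam}^{u+d}\le C\,C_*^k\sum_{x\in E_k}\prod_{j<k}\phi_N(f^{jN}x).$$
By (13) the right side tends to zero. Taking forward images gives $\mathcal H^{u+d}(W^u(\Lambda))=0$.

**No blender.** Let $\Delta$ be a $C^1$ disk of dimension $s-d$. Compose the flows of finitely many vector fields spanning $TM$. This gives diffeomorphisms $H_t$, $t\in\mathbb R^l$, with $H_0=\mathrm{id}$, such that $(t,p)\mapsto H_t(p)$ is a submersion for small $t$ and $p\in\Delta$.

The preimage of $W^u(\Lambda)$ under this submersion is locally the product of a piece of $W^u(\Lambda)$ with $\mathbb R^{l-u-d}$. So it has zero $\mathcal H^l$ measure, and its projection to $\mathbb R^l$ is Lebesgue null. Thus $H_t(\Delta)$ misses $W^u(\Lambda)$ for almost every small $t$, and $\Lambda$ is not a $d$-blender. ∎

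## References

[ACW] A. Avila, S. Crovisier, A. Wilkinson, *$C^1$ density of stable ergodicity*, Adv. Math. 379 (2021). Theorem numbers refer to arXiv:1709.04983.

[AMZ] H. Araújo, C. G. Moreira, A. Zamudio Espinosa, *Stable intersections of regular conformal Cantor sets with large Hausdorff dimensions*, arXiv:2102.07283.

[BCH] J. Ban, Y. Cao, H. Hu, *The dimensions of a non-conformal repeller and an average conformal repeller*, Trans. Amer. Math. Soc. 362 (2010).

[BD] C. Bonatti, L. J. Díaz, *Persistent nonhyperbolic transitive diffeomorphisms*, Ann. of Math. 143 (1996).

[Bi] S. Biebler, *Almost blenders and parablenders*, Ergodic Theory Dynam. Systems (online 2022); arXiv:2012.15528.

[BK] M. Brin, A. Katok, *On local entropy*, in Geometric Dynamics, Lecture Notes in Math. 1007 (1983).

[BR] P. G. Barrientos, A. Raibekas, *Robust tangencies of large codimension*, Nonlinearity 30 (2017).

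[CFH] Y. Cao, D.-J. Feng, W. Huang, *The thermodynamic formalism for sub-additive potentials*, Discrete Contin. Dyn. Syst. 20 (2008).

[DO] A. Douady, J. Oesterlé, *Dimension de Hausdorff des attracteurs*, C. R. Acad. Sci. Paris 290 (1980).

[KH] A. Katok, B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, with a supplement by A. Katok and L. Mendoza, Cambridge Univ. Press, 1995.

[MS] C. G. Moreira, W. L. L. R. Silva, *On the geometry of horseshoes in higher dimensions*, arXiv:1210.2623.

[MY] C. G. Moreira, J.-C. Yoccoz, *Stable intersections of regular Cantor sets with large Hausdorff dimensions*, Ann. of Math. 154 (2001).

[Z] E. Zehnder, *Note on smoothing symplectic and volume preserving diffeomorphisms*, in Geometry and Topology, Lecture Notes in Math. 597 (1977).
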